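\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\let\pd=\partial

\begin{document}
\title{Collapsing with Bounded Curvature and Negative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed manifolds with $\sec\geq-1$, $\Ric<0$, bounded diameter and arbitrarily small volume are constructed in every dimension $n\geq3$. The Margulis--Heintze volume bound therefore does not extend to negative Ricci curvature. For $n\geq4$ such metrics are shown to exist on every closed manifold with a locally free circle action. For $n=3$, with the diameter unrestricted, the infimum of the volume is determined for every prime orientable manifold, and it is shown to vanish for a closed orientable manifold exactly when this is a graph manifold.
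\end{abstract}
\maketitle

\section{INTRODUCTION}

A classical theorem of Bochner [Bo] states that a closed manifold of negative Ricci curvature has no nonzero Killing field. On the other hand, a manifold that collapses with bounded sectional curvature acquires approximate local symmetries, and the standard way to produce a collapse is to shrink the orbits of local isometric torus actions [CG]. One therefore expects negative curvature to prevent collapse. For a closed $n$-manifold $M$, the following is known.

1) If $-1\leq\sec<0$, then $\vol M\geq v(n)>0$. This is the theorem of Margulis and Heintze (see [Gr]).

2) The same conclusion holds if $-1\leq\sec\leq0$ and $\Ric<0$ at some point (see [BGS], [CCR], and [QZ] for a recent noncompact version).

3) If $\Ric<0$, the metric is not invariant under any nontrivial pure F-structure. If moreover $\sec\geq-1$, $\Ric\leq-\lambda<0$ and $\diam M\leq D$, then $\vol M\geq v(n,\lambda,D)>0$. Both results are due to Rong [Ro1]; see also [Ro2, Th.\ 3.9] and [Hu, \S7].

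These facts lead to the question whether
\[
\sec\geq-1\ \text{ and }\ \Ric<0\quad\Longrightarrow\quad\vol M\geq v(n)>0. \tag{$*$}
\]
I know $(*)$ as a conjecture ascribed to Gromov in connection with [Ro1], though I give this attribution from memory. The hypotheses of $(*)$ force $\sec<n-2$, so it is a statement about collapse with bounded curvature. For $n=2$ it follows from the Gauss--Bonnet formula. Metrics with $\Ric<0$ exist on all closed manifolds of dimension $n\geq3$, by Gao and Yau [GY] and Lohkamp [Lo], so what is at issue is the simultaneous control of curvature and volume.

We show that $(*)$ is false for every $n\geq3$, and that it remains false under a diameter bound. Bochner's argument says that the squared length of a Killing field is subharmonic, and there are two ways to give it an outlet. One is to break the symmetry on the scale of the short circles themselves. The other is to let the circles grow until they are no longer short, while a second family of circles takes over.

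The first way is taken in Sections 3 and 4. Lemma 3.1 shows that if the metric transverse to circles of length $2\pi\e$ oscillates with amplitude $\e^2$ in the direction of a trace-free, divergence-free tensor, then the curvature stays bounded and the Ricci curvature along the circles is lowered by a term of order $\e^2$. A dilation along the circles distributes this gain over the manifold. As a consequence (Theorem 3.2), the product of a hyperbolic surface with a short circle is a smooth limit of metrics with $\Ric<0$. Corollary 3.3 gives, for each $n\geq3$ and $\delta>0$, a metric on a fixed closed $n$-manifold with
\[
-1\leq\sec\leq\delta,\qquad\Ric<0,\qquad\vol<\delta,
\]
and diameter bounded independently of $\delta$. Thus the bound $\sec\leq0$ in 2) cannot be relaxed at all, and the constant in 3) cannot be made independent of $\lambda$. Theorem 4.3 shows that every closed manifold of dimension at least four with a locally free circle action, for instance $S^5$ or $T^4$, collapses with bounded curvature, bounded diameter and $\Ric<0$.

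The second way is taken in Sections 5 and 6, and leads to a sharp result in dimension three. Lemma 5.2 removes the obstruction that the Gauss--Bonnet formula would seem to impose on the base of a circle bundle. Theorem 6.1 joins the resulting pieces by long necks. By Corollary 6.2, the infimum of the volume of a closed orientable prime $3$-manifold, taken over metrics with $\sec\geq-1$ and $\Ric<0$, is the total volume of its hyperbolic pieces. Every graph manifold collapses in this way. Section 7 describes the case of $S^3$.

Several of the devices used here are borrowed. That a rapid oscillation contributes a term of definite sign to the averaged Ricci tensor is familiar from high-frequency gravitational waves [Is]. Mason [Ma] dilates a bundle-like metric along the leaves by the solution of an elliptic equation in order to control the divergence of the mean curvature, and we use a simple form of this. Long regions in which one collapsing circle is exchanged for another come from Cheeger and Gromov [CG], and local conformal deformations of the Ricci tensor go back to Aubin and Ehrlich [Eh]. Section 4 depends on an extension theorem of Lohkamp, which is stated there.

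\section{THE CURVATURE FORMULAS}

Manifolds are smooth and connected, $S^1=\R/2\pi\mathbb Z$, and $\Delta=\tr\Hess$. When a metric is fixed we identify symmetric $2$-tensors with symmetric endomorphisms. We need two standard sets of formulas (cf.\ [Be, Chaps.\ 1, 9]).

First let $g=f^2d\tau^2+h_\tau$, where $h_\tau$ is a family of metrics on a manifold $U$ and $f>0$ is a function on $U$. Put $\nu=f^{-1}\pd_\tau$ and $A=(2f)^{-1}h_\tau^{-1}\pd_\tau h_\tau$. For $Y,Z$ tangent to $U$, the equations of Gauss, Codazzi and Riccati give
\begin{equation}\tag{1}
\begin{split}
\Ric(\nu,\nu)&=-f^{-1}\pd_\tau\tr A-\tr A^2-f^{-1}\Delta f,\\
\Ric(\nu,Y)&=(\dv A)(Y)-Y(\tr A),\\
\Ric(Y,Z)&=\big(\Ric_{h_\tau}-f^{-1}\pd_\tau A-(\tr A)A-f^{-1}\Hess f\big)(Y,Z).
\end{split}
\end{equation}
On the right, all operators and identifications refer to $h_\tau$.

Next let $S^1$ act locally freely on $M$, with generating vector field $X$.

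\begin{dfn}
A {\bf transverse metric} is an invariant nonnegative symmetric $2$-tensor $h$ whose kernel is $\R X$. A {\bf connection} is an invariant $1$-form $\theta$ with $\theta(X)=1$. We write $F=d\theta$.
\end{dfn}

A transverse metric is a Riemannian metric on each local quotient of $M$ by the flow of $X$. We compute $\Ric_h$, $\Hess$, $\Delta_h$ and the codifferential $\delta$ there. Let $u>0$ be invariant and let $g=h+u^2\theta^2$. With $\nu=X/u$, with $Y,Z\in\ker\theta$, and with $|F|^2=\sum_{i,j}F_{ij}^2$, we have
\begin{equation}\tag{2}
\begin{split}
\Ric(\nu,\nu)&=-u^{-1}\Delta_hu+\tfrac14u^2|F|^2,\\
\Ric(\nu,Y)&=\tfrac12u^{-2}\,\delta(u^3F)(Y),\\
\Ric(Y,Z)&=(\Ric_h-u^{-1}\Hess u)(Y,Z)-\tfrac12u^2\langle i_YF,i_ZF\rangle.
\end{split}
\end{equation}
In particular, a warped product $h+f^2dx^2$ with one-dimensional fibre has negative Ricci curvature if and only if
\begin{equation}\tag{3}
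\Delta_hf>0\quad\text{and}\quad\Hess f>f\Ric_h.
\end{equation}
These conditions are unaffected when $h$ or $f$ is multiplied by a positive constant.

\section{CONSTRUCTION OF THE OSCILLATING METRICS}

\begin{dfn}
A symmetric $2$-tensor $S$ is a {\bf TT tensor} if $\tr S=0$ and $\dv S=0$.
\end{dfn}

On a closed orientable surface of genus at least two, the real part of a holomorphic quadratic differential is a TT tensor. On any closed Riemannian manifold of dimension at least three, the TT tensors form an infinite-dimensional space [BEM].

Let $(U,h)$ be compact of dimension $d$, possibly with boundary. Let $S$ be a TT tensor and $\psi\geq0$ a smooth function on $U$. Write $\varphi$ for the coordinate on $S^1$ and set
\[
\beta=-\frac{|S|^2\cos2\varphi}{8d},\qquad|S|^2=\tr S^2.
\]
For $a,\e\in(0,1]$ we define a metric on $U\times S^1$ by
\begin{equation}\tag{4}
g_{a,\e}=\e^2f^2d\varphi^2+h\Big(\exp\big(2a\e^2\cos\varphi\,S+2a^2\e^4\beta I\big)\,\cdot\,,\,\cdot\Big),\qquad f=1+a^2\e^2\psi.
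\end{equation}
Let $\tau=\e\varphi$ and $\nu=f^{-1}\pd_\tau$, and let $Y_1,\dots,Y_d$ be an $h$-orthonormal frame. The constants implied by $O(\cdot)$ in the next lemma depend only on $h,S,\psi$.

\begin{lem}
The metric $g_{a,\e}$ is uniformly equivalent to $d\tau^2+h$ and has uniformly bounded sectional curvature. In the frame $(a\e)^{-1}\nu,Y_1,\dots,Y_d$, its Ricci tensor has the matrix
\begin{equation}\tag{5}
\begin{pmatrix}-\Delta_h\psi-\frac12|S|^2&0\\0&\Ric_h+a\cos\varphi\,S\end{pmatrix}+O(a\e^2).
\end{equation}
\end{lem}

\begin{proof}
The uniform equivalence is clear from (4). The coefficients of $g_{a,\e}-(d\tau^2+h)$ are $O(a\e^2)$, as are their derivatives along $U$, and each derivative in $\tau$ costs a factor $\e^{-1}$. So this difference is $O(a)$ in $C^2$, which bounds the curvature.

We apply (1). All the endomorphisms in the exponent of (4) commute, so
\[
A=f^{-1}\big(-a\e\sin\varphi\,S+a^2\e^3\beta_\varphi I\big).
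\]
Since $\tr S=0$ and $\beta_{\varphi\varphi}=|S|^2\cos2\varphi/(2d)$,
\begin{align*}
f^{-1}\pd_\tau\tr A&=\tfrac12f^{-2}a^2\e^2|S|^2\cos2\varphi,\\
\tr A^2&=f^{-2}a^2\e^2|S|^2\sin^2\varphi+O(a^4\e^6).
\end{align*}
Now $\frac12\cos2\varphi+\sin^2\varphi=\frac12$. Also $f-1$ and $h_\tau-h$ are $O(a\e^2)$ in $C^2(U)$. Hence
\[
\Ric(\nu,\nu)=-a^2\e^2\big(\tfrac12|S|^2+\Delta_h\psi+O(a\e^2)\big).
\]
Because $\dv_hS=0$, we have $\dv_{h_\tau}(f^{-1}S)=O(a\e^2)$, and therefore $\Ric(\nu,Y_i)=O(a^2\e^3)$. Finally, $f^{-1}\pd_\tau A=-a\cos\varphi\,S+O(a\e^2)$, and the other terms in the last line of (1) add up to $\Ric_h+O(a\e^2)$. Together these give (5).
\end{proof}

The vectors of this frame have length $O(1/a\e)$. So if the matrix (5) is bounded above by a fixed negative constant, then $\Ric\leq-ca^2\e^2$ for a fixed $c>0$.

\begin{thm}
Let $(N,h)$ be closed with $\Ric_h<0$, and suppose that it is an orientable surface or has dimension at least three. Then there are $S,\psi$ and $a_0,c>0$ such that the metrics $g_{a,\e}$ on $N\times S^1$ satisfy
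\[
\Ric\leq-ca^2\e^2\qquad\text{for all }0<a\leq a_0,\ 0<\e\leq1.
\]
In particular, for each $\e\in(0,1]$ the product metric $h+\e^2d\varphi^2$ is a $C^\infty$ limit of metrics of negative Ricci curvature.
\end{thm}

\begin{proof}
Choose a TT tensor $S\not\equiv0$ and let $m>0$ be the mean value of $\frac12|S|^2$. The equation $\Delta_h\psi=m-\frac12|S|^2$ has a smooth solution, and by adding a constant we may take $\psi\geq0$. The matrix (5) is then $\operatorname{diag}(-m,\Ric_h)+O(a)$, uniformly in $\e$. For the last assertion, fix $\e$ and let $a\to0$ in (4).
\end{proof}

\begin{cor}
Let $n\geq3$ and let $\Sigma$ be a closed orientable surface of constant curvature $-1/2$. For every $\delta>0$ there is a metric on $\Sigma\times T^{n-2}$ with
\[
-1\leq\sec\leq\delta,\qquad\Ric<0,\qquad\vol<\delta,\qquad\diam<\diam\Sigma+\delta.
\]
Thus $(*)$ is false in every dimension $n\geq3$, even for manifolds of bounded diameter.
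\end{cor}

\begin{proof}
Fix a small $\e$ and take the product of $\Sigma$ with $n-2$ circles of length $2\pi\e$. It has $-1/2\leq\sec\leq0$, and it satisfies the required strict inequalities for volume and diameter. Adding the circles one at a time and applying Theorem 3.2 at each step, we see that this metric is a $C^\infty$ limit of metrics with $\Ric<0$. Any sufficiently close one will do.
\end{proof}

{\it Remark} 1. In Theorem 3.2 take $\e=1/k$, and pull back by the $k$-fold covering of the circle. This gives metrics with $\Ric<0$ and at least $k$ isometries, all lying within $O(a)$ of one fixed metric in $C^2$. Bounds on curvature, diameter and injectivity radius therefore do not control the order of the isometry group, unless $\Ric$ is also bounded away from zero (compare [Ka]).

\section{EXTENSION TO CIRCLE ACTIONS}

In this section $M$ is closed of dimension $n=d+1\geq4$ and carries a locally free circle action. After dividing the circle by a finite subgroup, we may assume the action is effective. Let $M_0$ be the open set where it is free, and let $B_0=M_0/S^1$. We will use the following result [Lo, Th.\ E].

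\medskip
\noindent{\bf Lohkamp's extension theorem.} {\it Let $B$ be a manifold of dimension at least three, $E\subset B$ a closed set, and $h_0$ a metric with $\Ric<0$ on an open neighborhood of $E$. Then $B$ has a metric with $\Ric<0$ that equals $h_0$ on $E$.}
\medskip

In both of our applications the complement of $E$ is relatively compact.

\begin{lem}
$M$ has a transverse metric $h$ with $\Ric_h<0$.
\end{lem}

\begin{proof}
There are finitely many isotropy groups. Hence $M\setminus M_0=Z_1\cup\dots\cup Z_k$, where each $Z_j$ is the fixed set of a subgroup of prime order. Each $Z_j$ is a closed invariant submanifold whose components have positive codimension.

We first arrange $\Ric_h<0$ near $M\setminus M_0$, by induction on $j$. Suppose that $\Ric_h<0$ on an invariant open set $W\supset Z_1\cup\dots\cup Z_{j-1}$; for $j=1$ we take $W$ empty and $h$ arbitrary. Choose an invariant function $\chi$ with values in $[0,1]$ that vanishes near $Z_1\cup\dots\cup Z_{j-1}$ and equals $1$ outside $W$. Choose a smooth invariant function $q$ that near $Z_j$ is the squared distance to $Z_j$ for some invariant Riemannian metric. Along $Z_j$ we have $q=0$, $dq=0$, $\Hess q\geq0$ and $\Delta_hq>0$. So along $Z_j$ the Ricci tensor of $e^{2C\chi q}h$ is
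\[
\Ric_h-C\chi\big((d-2)\Hess q+(\Delta_hq)h\big).
\]
This is negative on $Z_j\cap W$ for every $C>0$, and on the compact set $Z_j\setminus W$ for large $C$. Nothing has changed near $Z_1\cup\dots\cup Z_{j-1}$, so the induction proceeds.

Now take a closed invariant neighborhood of $M\setminus M_0$ on which $\Ric_h<0$. Its intersection with $M_0$ projects to a closed subset of $B_0$, and the extension theorem completes the proof.
\end{proof}

Fix a closed ball $D\subset B_0$ and a trivialization of the bundle $M_0\to B_0$ over a neighborhood of $D$. Fix a connection $\theta$ that equals $d\varphi$ over a neighborhood of $D$. For a transverse metric $h$ with $\Ric_h<0$, define the invariant function
\[
\rho=\tfrac14|F|^2+\tfrac14(-\Ric_h)^{-1}(\delta F,\delta F).
\]
It measures the loss caused by the twisting of the bundle, and it vanishes over $D$. The next lemma says that the gain in Lemma 3.1 can be made to exceed this loss. Integrals over $M$ are taken with respect to $h+\theta^2$.

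\begin{lem}
There are a transverse metric $h$ and a TT tensor $S$, supported in the interior of $D$, such that $\Ric_h\pm S<0$ everywhere and
\[
\int_M\tfrac12|S|^2>\int_M\rho.
\]
\end{lem}

\begin{proof}
Start with the metric of Lemma 4.1. The torus $T^{d-1}$ embeds in $\R^d$ as a hypersurface, so we can embed $[-1,2]\times T^{d-1}$ in the interior of $D$. Give it the hyperbolic metric $dt^2+R^2e^{2t}|dx|^2$, where $R>0$ is a parameter. By the extension theorem there is a transverse metric with negative Ricci curvature that equals this one on $[0,1]\times T^{d-1}$ and equals the original one outside $D$. Since $F=0$ over $D$, the number $\int_M\rho$ does not depend on $R$.

Let $\chi\not\equiv0$ be a function with values in $[0,1]$ and compact support in $(0,1)$. Define $S$ by
\[
S\pd_{x_1}=\chi(t)\pd_{x_1},\qquad S\pd_{x_2}=-\chi(t)\pd_{x_2},
\]
with $S$ annihilating the other coordinate fields. This makes sense because $d-1\geq2$. The only nonzero Christoffel symbols have exactly one index $t$, and the coefficients of $S$ depend only on $t$. It follows that $\dv S=-(\tr S)\,dt=0$. On the support of $S$ we have $\Ric_h=-(d-1)h\leq-2h$, so $\Ric_h\pm S<0$. Finally, $\int_M|S|^2$ is a positive multiple of $R^{d-1}$, and we take $R$ large.
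\end{proof}

\begin{thm}
Let $M$ be a closed manifold of dimension at least four with a locally free circle action. There are constants $c,C>0$ and, for all small $\e>0$, metrics $g_\e$ on $M$ with
\[
|\sec|\leq1,\qquad\Ric\leq-c\e^2,\qquad\diam\leq C,\qquad\vol\leq C\e.
\]
\end{thm}

\begin{proof}
Take $h,S$ from Lemma 4.2, and let $m>0$ be the mean value of $\frac12|S|^2-\rho$. On $(M,h+\theta^2)$ solve
\begin{equation}\tag{6}
\Delta\psi=\rho-\tfrac12|S|^2+m,\qquad\psi\geq0.
\end{equation}
The solution is unique up to a constant, so it is invariant. The orbits are geodesics, so $\Delta\psi=\Delta_h\psi$. Define $g_\e$ to be the metric $g_{1,\e}$ of (4) on $D\times S^1$, and
\[
g_\e=h+\e^2(1+\e^2\psi)^2\theta^2
\]
elsewhere. The two expressions agree near $\pd D\times S^1$, where $S=0$ and $\theta=d\varphi$.

We compute the Ricci tensor in the frame $\e^{-1}\nu,Y_1,\dots,Y_d$, where the $Y_i\in\ker\theta$ are $h$-orthonormal. Over $D$, by (5) and (6), its matrix is
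\[
\operatorname{diag}(-m,\ \Ric_h+\cos\varphi\,S)+O(\e^2).
\]
Elsewhere, by (2) and (6), it is
\[
\begin{pmatrix}-m-\rho+\frac14|F|^2&\frac12\delta F\\ \frac12\delta F&\Ric_h\end{pmatrix}+O(\e^2).
\]
In the latter matrix the Schur complement of the block $\Ric_h$ is $-m$, by the definition of $\rho$. Both leading matrices are thus negative definite. By compactness, $\Ric\leq-c\e^2$ for small $\e$.

Over $D$ the curvature is bounded by Lemma 3.1. Elsewhere choose local coordinates with $X=\pd_\varphi$ and $\theta=d\varphi+\alpha$. With $\tau=\e\varphi$, the metric is $h+(1+\e^2\psi)^2(d\tau+\e\alpha)^2$, which converges smoothly to $h+d\tau^2$. So the curvature is bounded there too. Since $g_\e$ is uniformly equivalent to $h+\e^2\theta^2$, the bounds on diameter and volume follow. Multiplying $g_\e$ by a fixed constant gives $|\sec|\leq1$.
\end{proof}

{\it Remark} 2. The theorem applies to the spheres $S^{2k+1}$ with $k\geq2$, to all compact Lie groups and nilmanifolds of dimension at least four, and to $N\times S^1$ for every closed $N$ of dimension at least three.

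\section{THE CAPS}

We now turn to dimension three, where the base of a circle action is a surface and need not admit negative curvature. We will work with metrics of the form
\begin{equation}\tag{7}
e^{2\sigma}ds^2+e^{2u_1}dx_1^2+e^{2u_2}dx_2^2,\qquad\sigma-u_1-u_2=\text{const},
\end{equation}
where $\sigma,u_1,u_2$ are functions of $s$. Any metric $dt^2+e^{2u_1(t)}dx_1^2+e^{2u_2(t)}dx_2^2$ takes this form, with any prescribed value of the constant, on setting $ds=e^{-\sigma}dt$. A dot denotes $d/ds$, and we call $v=(v_1,v_2)=(\dot u_1,\dot u_2)$ the {\it velocity}. By (1), applied in the variable $t$, the Ricci tensor is diagonal with eigenvalues
\begin{equation}\tag{8}
-e^{-2\sigma}\dot v_1,\qquad-e^{-2\sigma}\dot v_2,\qquad-e^{-2\sigma}(\dot v_1+\dot v_2-2v_1v_2).
\end{equation}

\begin{dfn}
A path $v(s)$ in $\R^2$ is {\bf admissible} if the three quantities $\dot v_1$, $\dot v_2$ and $\dot v_1+\dot v_2-2v_1v_2$ are positive. Inequalities between vectors are understood componentwise.
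\end{dfn}

Thus (7) has $\Ric<0$ exactly when its velocity is admissible.

\begin{lem}
Let $v\leq w$ be admissible paths on an interval, and let $\chi$ be a smooth nondecreasing function with values in $[0,1]$. Then $\bar v=(1-\chi)v+\chi w$ is admissible. Each of its three quantities is at least the corresponding convex combination of those of $v$ and $w$.
\end{lem}

\begin{proof}
This follows from the identities
\begin{align*}
\dot{\bar v}_i&=(1-\chi)\dot v_i+\chi\dot w_i+\dot\chi\,(w_i-v_i),\\
\bar v_1\bar v_2&=(1-\chi)v_1v_2+\chi w_1w_2-\chi(1-\chi)(w_1-v_1)(w_2-v_2).\qedhere
\end{align*}
\end{proof}

The next lemma allows a surface of any topology, even a disc, to have a cusp-shaped boundary on which the warping function is nearly constant.

\begin{lem}
Let $\Sigma$ be a compact orientable surface with nonempty boundary. For all small $\eta>0$ there are a metric $h$ and a function $f>0$ on $\Sigma$ satisfying (3), such that near each boundary circle
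\begin{equation}\tag{9}
h=dt^2+e^{-2t}dy^2,\qquad f=1+\eta k(t),\qquad k'>0.
\end{equation}
Here $t\leq0$ is minus the distance to the boundary and $y$ is arc length along it. The coordinates $(t,y)$ and the functions $k$ do not depend on $\eta$.
\end{lem}

\begin{proof}
We first remove two discs from $\Sigma$ and then put them back.

1. Let $\Sigma_1$ be $\Sigma$ minus two open discs. Call the two new boundary circles {\it inner} and the others {\it outer}. Since $\Sigma_1$ has negative Euler characteristic, we can realize it as a hyperbolic surface of finite area whose cusps have been cut off along horocycles. Near every boundary circle the metric $h$ then has the form in (9).

Solve $\Delta\psi_1=1$ with $\psi_1=0$ on the inner circles and $\psi_1=\Lambda$ on the outer ones. By Hopf's lemma, applied to the harmonic function with boundary values $0$ and $1$, for large $\Lambda$ we have $\pd_t\psi_1<0$ on the inner circles and $\pd_t\psi_1>0$ on the outer ones.

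Consider one boundary circle. Choose a number $b>\max\pd_t\psi_1$ of the same sign as $\pd_t\psi_1$ there, and put
\[
k(t)=\psi_1|_{t=0}+bt+Ct^2.
\]
For large $C$ we have $\Delta k=k''-k'>0$ at $t=0$. For small $t_0>0$, on $[-t_0,0]$ we still have $\Delta k>0$ and $k'$ has the sign of $b$, while $k<\psi_1$ at $t=-t_0$. Add to $k$ a positive constant so small that this last inequality persists. Then $k>\psi_1$ near $t=0$.

On the collar, replace $\psi_1$ by $\frac12\big(\psi_1+k+\gamma(\psi_1-k)\big)$, where $\gamma$ is smooth and convex and equals the absolute value outside a sufficiently small interval about $0$. Since $|\gamma'|\leq1$ and $\gamma''\geq0$, the Laplacian remains positive. Doing this at every circle, we obtain $\psi$ with $\Delta\psi>0$ on $\Sigma_1$ and $\psi=k(t)$ near each boundary circle. As $\Ric_h=-h$, the function $f=1+\eta\psi$ satisfies (3) for small $\eta$. We fix such an $\eta$.

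2. Next we describe a cap. Let $(r,x_2)$ be polar coordinates on the plane, let $G=r^2/2+r^4/4$, and for $\kappa>0$ put
\[
h_c=(1+r^2)\big(e^{2G}dr^2+r^2dx_2^2\big),\qquad f_c=\kappa e^G.
\]
Both are smooth at the origin. The metric $h_c+f_c^2dx_1^2$ has the form (7), with $\sigma=u_1+u_2$ and $ds=dr/(\kappa r)$. Its velocity is
\begin{equation}\tag{10}
v_1=\kappa r^2(1+r^2),\qquad v_2=\kappa\,\frac{1+2r^2}{1+r^2}.
\end{equation}
We find $\dot v_1=2\kappa^2r^2(1+2r^2)=2v_1v_2$ and $\dot v_2=2\kappa^2r^2(1+r^2)^{-2}$. By (8), the Ricci eigenvalues are
\[
-2e^{-2G}\frac{1+2r^2}{1+r^2}\qquad\text{and, twice,}\qquad-\frac{2e^{-2G}}{(1+r^2)^3}.
\]
They are negative everywhere, including at $r=0$.

3. Near an inner circle, write $h+f^2dx_1^2$ in the form (7), with $x_2\in S^1$ proportional to $y$ and $\sigma=u_1+u_2$. Let $s\in[-\iota,\iota]$ increase toward the interior of $\Sigma_1$. The velocity $w$ is admissible. Both of its components are positive, because $f$ and the length of the horocycles increase with $s$.

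On the cap put $r=Re^{\kappa s}$, and choose $\kappa$ so that $f_c=f$ at $s=0$. Thus $\kappa$ is a fixed multiple of $e^{-G(R)}$. By (10), the velocity $v$ of the cap tends to $0$ uniformly on $[-\iota,\iota]$ as $R\to\infty$. Fix $R$ so that $v<w$ there.

Let $\chi$ be nondecreasing, equal to $0$ near $-\iota$ and to $1$ near $\iota$. We can choose it so that
\begin{equation}\tag{11}
\int_{-\iota}^{\iota}(\chi-\mathbf 1_{\{s>0\}})(w_1-v_1)\,ds=0.
\end{equation}
Indeed, the integral is positive if $\chi$ rises within $(-\iota,0)$ and negative if it rises within $(0,\iota)$, so a convex combination of two such functions will do.

On $[-\iota,\iota]$ take the metric (7) that has velocity $(1-\chi)v+\chi w$ and agrees with that of $\Sigma_1$ near $s=\iota$. By Lemma 5.1 it has $\Ric<0$. Near $s=-\iota$, its function $u_1$ agrees with that of the cap, by (11). Its functions $u_2$ and $\sigma$ differ from those of the cap by one and the same constant. So it continues smoothly as $C'h_c+f_c^2dx_1^2$ for some $C'>0$, and this metric also satisfies (3). Filling in both inner circles in this way gives the required data on $\Sigma$.
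\end{proof}

\section{THE NECKS}

\begin{thm}
Let $M$ be a closed orientable $3$-manifold. Suppose that $M$ can be cut along finitely many disjoint tori into pieces, each of which is Seifert fibred or has a complete hyperbolic metric of finite volume on its interior. Let $V$ be the total volume of the hyperbolic pieces. Then for every $\delta>0$ there is a metric on $M$ with
\[
|\sec|\leq1,\qquad\Ric<0,\qquad\vol<V+\delta.
\]
If there are no hyperbolic pieces, then there are $c,C>0$ and, for all small $\e>0$, metrics with $|\sec|\leq1$ and
\[
\Ric\leq-c|\log\e|^{-2},\qquad\diam\leq C|\log\e|,\qquad\vol\leq C\e|\log\e|.
\]
\end{thm}

The tori are not assumed incompressible.

\begin{proof}
If $M$ is itself a hyperbolic piece there is nothing to prove. Otherwise we proceed in five steps.

1. {\it The decomposition.} We may assume that every Seifert piece is a product $\Sigma\times S^1$, with $\Sigma$ as in Lemma 5.2. To arrange this, cut out the parts lying over enough M\"obius bands to make the base orientable; each such part is also Seifert fibred over a disc. Then cut out solid tori around all exceptional fibres and around one regular fibre in each piece. The solid tori are products. What remains consists of orientable circle bundles over orientable surfaces with boundary, and these are trivial.

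Suppose that a cutting torus has hyperbolic pieces on both sides, or has product pieces with isotopic fibres on both sides. Then we thicken it to a new piece, an annulus times $S^1$, whose fibre is not isotopic to a neighboring fibre. After this, every cutting torus $T$ has a product piece on one side, which we call the left. On the right it has either a hyperbolic piece or a product piece with a different fibre.

Give the base of each product piece the data $(h,f)$ of Lemma 5.2. The boundary tori of all the pieces then have natural affine structures, and by an isotopy we make the gluing maps affine. On $T$ choose linear coordinates $(x_1,x_2)$, not necessarily with integer periods, as follows. The field $\pd_{x_1}$ generates the circle action on the left. If the right side is a product piece, $\pd_{x_2}$ generates its circle action. If it is hyperbolic, the metrics on its horospherical tori are multiples of $dx_1^2+dx_2^2$.

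2. {\it The product pieces.} On each product piece choose a connection $\theta$ that equals $dx_1$ near the boundary tori of which the piece is the left side, and $dx_2$ near the others. Give the piece the metric $h+\e^2f^2\theta^2$. By (2), as $\e\to0$ its Ricci tensor converges uniformly, in orthonormal frames, to that of $h+f^2dx^2$. So for fixed $\eta$ and small $\e$ it is uniformly negative and bounded. In dimension three this bounds the sectional curvature. The volume is $O(\e)$.

3. {\it The hyperbolic pieces.} Let $K>1$. Choose a smooth function $p$ on an interval $[0,t_K]$ with $0\leq p'\leq1$, with $p=1$ on $[0,1]$, and with $p=K$ near $t_K$. Let $b(t)=\exp\int_0^tp$. The metric
\begin{equation}\tag{12}
dt^2+\e\,b(t)^2(dx_1^2+dx_2^2)
\end{equation}
on $[0,t_K]\times T$ has sectional curvatures between $-K^2-1$ and $-1$, since the extreme values are $-p^2$ and $-p^2-p'$.

Scale the hyperbolic pieces to curvature $-K^2$. For small $\e$, the end of (12) near $t_K$ is isometric to a slab of the corresponding cusp. We cut off each cusp there and attach (12). For fixed $K$, the resulting pieces have total volume at most $K^{-3}V+O(\e)$.

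4. {\it The necks.} On both sides of a cutting torus, the metric on a collar has the form (7). We normalize it by $\sigma=u_1+u_2-\log\e$ and let $s$ increase from left to right. On the left it is
\[
dt^2+\e^2f^2dx_1^2+\ell^2e^{-2t}dx_2^2,
\]
where $\ell>0$ is independent of $\eta$ and $\e$. Its velocity is $v^-=\ell e^{-t}(f',-f)$. On the right, a product piece likewise gives $v^+=\ell'e^{-t}(f,-f')$, while a hyperbolic piece gives $v^+=e^{2t}(1,1)$. These paths are admissible, and they do not depend on $\e$ or $K$.

Fix $\mu\in(0,1)$ smaller than all the numbers $\ell,\ell'$. As $\eta\to0$, we have $f\to1$ and $f'\to0$ on the collars. So we can fix $\eta$, and then $\iota>0$, such that on closed collars of $s$-length $\iota$
\begin{equation}\tag{13}
v^-<(\mu,-\mu)<v^+.
\end{equation}

We replace the two collars at $T$ by a neck $[0,L]\times T$. Here $L=\mu^{-1}|\log\e|$ if the right side is a product piece, and $L=(2\mu)^{-1}|\log\e|$ if it is hyperbolic. Regard $v^-$ as defined on $[0,\iota]$ and $v^+$ on $[L-\iota,L]$. The values of $u=(u_1,u_2)$ at the ends of the neck are prescribed by the adjoining pieces. Up to bounded terms, $u(0)$ is $(\log\e,0)$, and $u(L)$ is $(0,\log\e)$ or $\frac12(\log\e,\log\e)$ respectively. In both cases
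\begin{equation}\tag{14}
u(L)-u(0)=L(\mu,-\mu)+O(1).
\end{equation}

Fix a smooth nonincreasing function $\chi_-$ that equals $1$ near $0$ and vanishes for $s\geq\iota/2$. Let $\chi_+(s)=\chi_-(L-s)$ and $\chi_0=1-\chi_--\chi_+$. For $m\in\R^2$ put
\begin{equation}\tag{15}
w(s)=m+\frac{s-L/2}{L^2}\,(1,1),\qquad v=\chi_-v^-+\chi_0w+\chi_+v^+.
\end{equation}
The condition $\int_0^Lv\,ds=u(L)-u(0)$ is a linear equation for $m$, with coefficient $\int\chi_0=L+O(1)$. By (14), its solution is $m=(\mu,-\mu)+O(1/L)$. With this $m$, the metric (7) with velocity $v$ and initial value $u(0)$ joins the two pieces smoothly.

Let $\e$ be small. Then $\dot w_1=\dot w_2=L^{-2}$ and $w_1w_2<0$, so $w$ is admissible, and its three quantities are all at least $L^{-2}$. By (13), we have $v^-<w$ on $[0,\iota]$ and $w<v^+$ on $[L-\iota,L]$. Lemma 5.1 shows that $v$ is admissible, with the same lower bound $L^{-2}$.

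The function $\dot\sigma=v_1+v_2$ is bounded, and it is $O(1/L)$ on $[\iota,L-\iota]$. Since $\sigma(0)$ is independent of $\e$, it follows that $\sigma$ is bounded on the whole neck, uniformly in $\e$. So are $v$ and $\dot v$. By (8), the neck has uniformly bounded curvature and $\Ric\leq-cL^{-2}$. Its length is $O(L)$. Its volume element is $\e e^{2\sigma}ds\,dx_1dx_2$, so its volume is $O(\e L)$.

5. {\it Conclusion.} We have constructed a metric on $M$ with $\Ric<0$. On the product pieces and the necks $|\sec|\leq C_0$, where $C_0$ is independent of $\e$ and $K$. Take $K^2+1\geq C_0$ and multiply the metric by $K^2+1$. Then $|\sec|\leq1$, and
\[
\vol M\leq(1+K^{-2})^{3/2}\,V+C_K\,\e|\log\e|.
\]
Choosing first $K$ large and then $\e$ small proves the first assertion. If there are no hyperbolic pieces, fix $K$. The second assertion then follows from the estimates in steps 2 and 4, since the product pieces have bounded diameter.
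\end{proof}

For a closed orientable $3$-manifold $M$, let $V(M)$ be the total volume of the hyperbolic pieces in the geometric decompositions of its prime factors. We use two consequences of Perelman's work (see [KL], especially \S93). First, a prime $M$ has a decomposition as in Theorem 6.1 with $V=V(M)$, and in general $V(M)=0$ if and only if $M$ is a graph manifold, that is, a union of Seifert pieces along tori. Second, every metric on $M$ with scalar curvature at least $-6$ has volume at least $V(M)$.

\begin{cor}
For a closed orientable $3$-manifold $M$, put
\[
v_-(M)=\inf\{\vol(M,g):\ \sec_g\geq-1,\ \Ric_g<0\}.
\]
Then $v_-(M)=0$ if and only if $M$ is a graph manifold. If $M$ is prime, then $v_-(M)=V(M)$.
\end{cor}

\begin{proof}
A metric with $\sec\geq-1$ has scalar curvature at least $-6$, so $v_-(M)\geq V(M)$. Theorem 6.1 gives the reverse inequality when $M$ is prime or is a graph manifold.
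\end{proof}

{\it Remark} 3. The lower bound does not use the sign of the Ricci curvature. For these manifolds, then, the requirement $\Ric<0$ does not raise the infimum of the volume at all.

\section{AN EXAMPLE}

Let us see what Theorem 6.1 gives for $S^3\subset\mathbb C^2$. The Hopf action is of no use for the method of Section 4, since $S^2$ has no metric of negative curvature. Instead we cut along the torus $|z_1|=|z_2|$ and set $x_j=\arg z_j$. On the solid torus $|z_1|\geq|z_2|$ we use the circle action that rotates $z_1$, and on the other the action that rotates $z_2$. Each base is a disc, which Lemma 5.2 builds from a thrice-punctured hyperbolic sphere and two caps.

There is a single neck. Up to bounded factors in the coefficients, its metric is
\[
ds^2+\e^2e^{2\mu s}dx_1^2+e^{-2\mu s}dx_2^2,\qquad0\leq s\leq\mu^{-1}|\log\e|.
\]
This model has the geometry of Sol, with Ricci eigenvalues $-2\mu^2,0,0$. The small linear term in (15) makes the two zero eigenvalues negative.

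The field $\pd_{x_1}$ is Killing on the first solid torus and on the neck. Its squared length is subharmonic there, as Bochner's formula requires, and the length grows from order $\e$ to order $1$. At that point the $x_1$-circles no longer contribute to the collapse, and the symmetry can be given up. Meanwhile the $x_2$-circles have become short, and the cross-sections have had area of order $\e$ throughout. The metric is invariant under a mixed F-structure, which is consistent with fact 3) of the Introduction.

\section{CONCLUDING REMARKS}

In all of our collapsing families, the upper bound for the Ricci curvature tends to zero. It is of order $-\e^2$ in Theorem 4.3, where the diameter is bounded, and of order $-|\log\e|^{-2}$ in Theorem 6.1, where the diameter grows. We have not shown that either rate is optimal, and the examples say nothing about the hypothesis $\Ric\leq-\lambda$ with $\lambda$ fixed.

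Two questions are left open. Cheeger and Gromov [CG] showed that every closed manifold with a polarized F-structure of positive rank admits metrics with bounded curvature and arbitrarily small volume. Our results suggest that for $n\geq3$ one can always require $\Ric<0$ as well, but we have proved this only for orientable $3$-manifolds and for locally free circle actions in higher dimensions. Also, we do not know exactly which $3$-manifolds collapse with $\Ric<0$, bounded curvature and bounded diameter. By Corollary 3.3, they include the product of a circle with any closed orientable surface of genus at least two.

\bigbreak
\centerline{References}
\bigbreak
\def\bb{\smallbreak\noindent}
\bb[BGS]\quad W. Ballmann, M. Gromov, and V. Schroeder, {\it Manifolds of Nonpositive Curvature}, Birkh\"auser, 1985.
\bb[Be]\quad A. Besse, {\it Einstein Manifolds}, Springer-Verlag, 1987.
\bb[Bo]\quad S. Bochner, Vector fields and Ricci curvature, {\it Bull.\ Amer.\ Math.\ Soc.} {\bf 52} (1946), 776--797.
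\bb[BEM]\quad J.-P. Bourguignon, D. Ebin, and J. Marsden, Sur le noyau des op\'erateurs pseudo-diff\'erentiels \`a symbole surjectif et non injectif, {\it C. R. Acad.\ Sci.\ Paris S\'er.\ A} {\bf 282} (1976), 867--870.
\bb[CCR]\quad J. Cao, J. Cheeger, and X. Rong, Local splitting structures on nonpositively curved manifolds and semirigidity in dimension 3, {\it Comm.\ Anal.\ Geom.} {\bf 12} (2004), 389--415.
\bb[CG]\quad J. Cheeger and M. Gromov, Collapsing Riemannian manifolds while keeping their curvature bounded I, {\it J. Differential Geom.} {\bf 23} (1986), 309--346.
\bb[Eh]\quad P. Ehrlich, Metric deformations of curvature I: Local convex deformations, {\it Geom.\ Dedicata} {\bf 5} (1976), 1--23.
\bb[GY]\quad L. Z. Gao and S.-T. Yau, The existence of negatively Ricci curved metrics on three manifolds, {\it Invent.\ Math.} {\bf 85} (1986), 637--652.
\bb[Gr]\quad M. Gromov, Manifolds of negative curvature, {\it J. Differential Geom.} {\bf 13} (1978), 223--230.
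\bb[Hu]\quad S. Huang, On the long-time behavior of immortal Ricci flows, arXiv:1908.05410.
\bb[Is]\quad R. Isaacson, Gravitational radiation in the limit of high frequency II, {\it Phys.\ Rev.} {\bf 166} (1968), 1272--1280.
\bb[Ka]\quad A. Katsuda, The isometry groups of compact manifolds with negative Ricci curvature, {\it Proc.\ Amer.\ Math.\ Soc.} {\bf 104} (1988), 587--588.
\bb[KL]\quad B. Kleiner and J. Lott, Notes on Perelman's papers, {\it Geom.\ Topol.} {\bf 12} (2008), 2587--2855.
\bb[Lo]\quad J. Lohkamp, Metrics of negative Ricci curvature, {\it Ann.\ of Math.} {\bf 140} (1994), 655--683.
\bb[Ma]\quad A. Mason, An application of stochastic flows to Riemannian foliations, arXiv preprint (1998).
\bb[QZ]\quad X. Qian and R. Zhang, Nonpositive curvature, global invariants, and geometric boundedness, arXiv:2612.47807.
\bb[Ro1]\quad X. Rong, A Bochner theorem and applications, {\it Duke Math.\ J.} {\bf 91} (1998), 381--392.
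\bb[Ro2]\quad X. Rong, Collapsed Riemannian manifolds with bounded sectional curvature, {\it Proc.\ ICM Beijing 2002}, arXiv:math/0304267.
\end{document}
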